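\documentclass[11pt,leqno]{article}
\usepackage{microtype}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\mc{\mathcal}
\def\mm{{\mathfrak m}}
\def\bk{{\mathbf k}}
\def\bR{{\mathbf R}}
\def\bK{{\mathbf K}}
\def\sR{{\mathsf R}}
\def\sL{{\mathsf L}}
\def\sC{{\mathsf C}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{prob}[theorem]{Problem}
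\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Existence of spectral network representatives in Fukaya categories with coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Haiden, Katzarkov, and Simpson conjectured that a holomorphic family of Bridgeland stability conditions over a surface integrates to a stability condition on the Fukaya category with coefficients, whose semistable objects are those represented by spectral networks.
We prove this conjecture for compact surfaces which are closed or have strictly convex boundary.
The family is arbitrary: it may be non-constant, have monodromy, and have dense phases.
The representatives are finite graphs with analytic edges, and they exist for every area form.
We also prove the accompanying uniqueness conjecture.
The proof glues stability conditions over a fine triangulation, applies semistable reduction, and recovers an exact network in the limit where the mesh goes to zero.
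\end{abstract}

\tableofcontents

\section{Introduction}

According to the conjectures of Thomas--Yau~\cite{ty} and Joyce~\cite{joyce}, the Fukaya category of a Calabi--Yau manifold carries a stability condition in the sense of Bridgeland~\cite{bridgeland} whose semistable objects are represented by special Lagrangians.
If the manifold is fibered over a Riemann surface $S$ with very small fibers, then special Lagrangians should degenerate to graphs on $S$, such as the finite webs of Gaiotto--Moore--Neitzke~\cite{gmn}.

Following a suggestion of Kontsevich, Haiden--Katzarkov--Simpson~\cite{hks} turned this limit into a precise problem.
The Fukaya categories of the fibers are replaced by a local system $\mc E$ of triangulated DG-categories on $S$, a \textit{schober without singular fibers}, equipped with a holomorphic family of stability conditions.
Given an area form and a finite set $M\subset S$ of marked points, there is a Fukaya category with coefficients $\mc F(S,M;\mc E)$ over the Novikov ring $\bR$.
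Its objects are finite graphs whose edges are labelled by objects of $\mc E$, together with a Maurer--Cartan element.
An object is a \textit{spectral network} of phase $\phi$ if its labels are semistable of phase $\phi$ at every point, the direction of the edge being taken into account.
Let $\bK$ be the Novikov field.

\begin{conj}[{\cite[Conjectures 1.1 and 4.8]{hks}}]
\label{conj_main}
The category $\mc F(S,M;\mc E)_{\bK}$ has a stability condition whose central charge is the integral of the fiberwise central charge over the graph, and for which an object is semistable of phase $\phi$ if and only if it is isomorphic to a spectral network of phase $\phi$.
\end{conj}

For $\mc E=\mathrm{Perf}(\bk)$, spectral networks are geodesics of a flat metric and the statement goes back to Haiden--Katzarkov--Kontsevich~\cite{hkk}; see~\cite{bs,haiden} for its 3-Calabi--Yau relatives.
In~\cite{hks} it is verified for a regular triangle and a regular hexagon with coefficients in the $A_2$ quiver, using a classification of the stable objects.
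Stability conditions on various categories with coefficients have been constructed algebraically~\cite{liu,kawatani,eh,alt}, but these constructions do not produce networks.
The existence of network representatives is the problem which motivated the program of categorical K\"ahler geometry of Haiden--Katzarkov--Kontsevich--Pandit~\cite{hkkp}, where it is left open.

Some convexity hypothesis is needed to keep networks from leaving the surface, and its form is left open in~\cite{hks}.
We call $\partial S$ \textit{strictly convex} if phases increase at a positive rate along it, away from $M$ (Definition~\ref{def_convex}).
For a constant family this is strict convexity in the flat metric.
Corners of any angle are allowed at $M$.
We assume that the ground field $\bk$ is algebraically closed and that each $\Ext^i$ in the fibers of $\mc E$ is finite-dimensional.
Our main result is the following, see Theorem~\ref{thm_main} in the main text.

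\begin{theorem}
\label{thm_intro}
Conjecture~\ref{conj_main} holds for every schober without singular fibers, every holomorphic family of stability conditions, and every area form on a compact surface which is closed or has strictly convex boundary.
\end{theorem}

The uniqueness of representatives is proved in~\cite{hks} for constant families and conjectured in general~\cite[Conjecture 4.10]{hks}.
We settle this as well, see Theorem~\ref{thm_unique}.

\begin{theorem}
Two spectral networks which are isomorphic over $\bK$ have the same support, and their labels are S-equivalent.
\end{theorem}

The main text also allows conical points at $M$. For constant coefficients this gives the following.

\begin{coro}
Let $\mc E$ be a single category with an arbitrary stability condition. Conjecture~\ref{conj_main} holds for the resulting constant family in the following cases.
\begin{enumerate}[(1)]
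\item $S\subset\CC$ is a strictly convex disk with any finite set of marked points.
\item $S$ is a closed Riemann surface of any genus, with a non-zero quadratic differential having at most simple poles, and $M$ contains the zeros and poles.
\end{enumerate}
\end{coro}

Case (1) contains the problem on irregular hexagons posed at the end of~\cite{hks}, as well as all the categories $\mc A_m\otimes\mc A_n$ of wild representation type.

Let us describe the method.
We do not run a curvature flow.
Instead we concentrate the area form at the vertices of a fine triangulation.
The central fiber of the resulting category over $\bR$ is a topological Fukaya category, and we construct a stability condition on it by gluing triangles.
Semistable reduction then replaces a given object by semistable pieces, and local estimates show that these converge, as the mesh goes to zero, to calibrated cycles supported on a finite graph.
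Collapsing onto this graph gives spectral networks for slightly wrong areas, and a finiteness theorem for matrix algebras removes the error.

Several ingredients have predecessors.
Semistable reduction is due to Langton~\cite{langton}, and its use to transfer a stability condition from the central to the general fiber of a curved deformation is in~\cite{hkkp}.
Deformations of surface categories by weights at punctures appear in~\cite{haiden,bvdk}.
The gluing starts from a stability condition of Collins--Polishchuk type~\cite{cp}, deforms it as Kawatani does for categories of morphisms~\cite{kawatani}, and ends with a massless limit of the kind studied in~\cite{bolognese,bppw}.
The regularity argument is in the spirit of~\cite{aa,bbb}.

The paper is arranged as follows.
Section~\ref{sec_alg} contains the algebra of masses and lattices.
In Section~\ref{sec_fuk} we extend the categories of~\cite{hks} to atomic area forms and prove uniqueness.
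The stability condition on the central fiber is constructed in Section~\ref{sec_glue}, and calibrated cycles are shown to be finite graphs in Section~\ref{sec_reg}.
The main theorem is proved in Section~\ref{sec_main}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Algebraic preliminaries}
\label{sec_alg}

Subsection~\ref{subsec_mass} fixes notation for stability conditions and proves two elementary lemmas.
In Subsection~\ref{subsec_lattices} we discuss twisted complexes over the Novikov ring and their semistable reduction.
Subsection~\ref{subsec_two} contains two further lemmas needed in the limit argument.

\subsection{Stability conditions and mass}
\label{subsec_mass}

All stability conditions satisfy the support property.
We write $X\geq a$, $X\in[a,b]$, and so on, if all Harder--Narasimhan (HN) phases of $X$ satisfy the given condition, and $X_{>a}\to X\to X_{\leq a}$ for the truncation triangle.
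The \textbf{mass} of an object with HN factors $A_i$ of phases $\phi_i$ is $m(X)=\sum|Z(A_i)|$.
It takes finitely many values below any bound.

We use the following facts~\cite{bridgeland,bayer}.
If $|Z'-Z|<\sin(\pi\eps)|Z|$ on semistable objects, with $\eps<1/8$, then $Z'$ is the central charge of a stability condition whose slicing is within distance $\eps$ of the given one.
Two stability conditions with the same central charge and slicings at distance $<1$ are equal.
A path of central charges lifts as long as the constant in the support property stays bounded.
Semistability of an object is a closed condition and stability is an open one.

For $\theta\in\RR$ put
\[
r_\theta(X):=\sum_{\theta<\phi_i\leq\theta+1}|Z(A_i)|\sin\pi(\phi_i-\theta).
\]
The function $\im(e^{-\pi i\theta}Z)$ is additive and non-negative on the heart of objects in $(\theta,\theta+1]$, and $r_\theta(X)$ is its value on $H^0(X)$.
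Hence $r_\theta(Y)\leq r_\theta(X)+r_\theta(X')$ for an exact triangle $X\to Y\to X'$.
Since $\int r_\theta\,d\theta=\frac2\pi m$, mass is subadditive, as in~\cite{ikeda}.
Integrating over a half-line gives, for $\delta>0$,
\begin{equation}
\label{tail}
m(Y_{>a+\delta})\leq C_\delta\left(m(X_{>a})+m(X'_{>a})\right),\qquad
m(Y_{\leq a-\delta})\leq C_\delta\left(m(X_{\leq a})+m(X'_{\leq a})\right).
\end{equation}
A version of the next lemma is also in~\cite{hkkp}.

\begin{lemma}
\label{lem_strict}
If $F>\theta\geq Q$ and $Q\to X\to F$ is a non-split exact triangle, then $m(X)<m(F)+m(Q)$.
\end{lemma}

\begin{proof}
We have $F>\theta>Q$ for $\theta$ in an open interval.
For such $\theta$ the non-zero map $F\to Q[1]$ induces a non-zero map $H^0(F)\to H^1(Q)$.
Its image has phases $<\theta+1$, so $r_\theta$ is positive on it.
Thus $r_\theta(X)<r_\theta(F)+r_\theta(Q)$.
\end{proof}

An exact functor $\Phi$ between categories with stability conditions has \textbf{width $\leq w$} if there is a constant $c$ such that $\Phi(X)\in[\phi+c-w,\phi+c]$ whenever $X$ is semistable of phase $\phi$.

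\begin{lemma}
\label{lem_width}
The kernel of a functor of width $\leq1$ is closed under taking HN factors.
Suppose that the image of a fully faithful functor $j$ is an intersection of such kernels, that $j$ preserves central charges, and that it changes phases by at most some constant $<1$. Then $j$ preserves semistability and phases.
\end{lemma}

\begin{proof}
If $\Phi(X)=0$, then $\Phi(X_{\leq\phi})\cong\Phi(X_{>\phi})[1]$.
The left side is $\leq\phi+c$ and the right side is $>\phi+c$, so both vanish.
In the second statement the target therefore induces a stability condition on the source, and it must equal the given one.
\end{proof}

If a functor raises all phases by $c$ and $X$ is semistable of phase $\phi$, then its right adjoint sends $X$ to an object $\leq\phi-c$ and its left adjoint sends $X$ to an object $\geq\phi-c$.
This is how widths will be estimated.

\subsection{Lattices and semistable reduction}
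\label{subsec_lattices}

Let $\bR$ be the Novikov ring over $\bk$, with maximal ideal $\mm$ and fraction field $\bK$.
Let $\mc A$ be a strictly unital curved $A_\infty$-category whose morphism spaces have the form $V\widehat\otimes_{\bk}\bR$, whose structure maps involve a discrete set of exponents of $t$, and whose curvature vanishes modulo $\mm$.

\begin{df}
A \textbf{lattice} is a twisted complex $(X,\delta)$ over $\mc A$ such that $\delta$ satisfies the Maurer--Cartan equation and is strictly triangular modulo $\mm$.
Its \textbf{reduction} $X_{\bk}$ is an object of $H^0\Tw(\mc A_{\bk})$, the category of one-sided twisted complexes.
Lattices, with morphisms $H^0(\Hom\otimes_{\bR}\bK)$, form a triangulated category $\mc L(\mc A)_{\bK}$.
\end{df}

The following standard facts hold over $\bR$ and over $\bR/t^c$, see~\cite[Section 2]{hks} and~\cite{fooo}.
\begin{enumerate}[(L1)]
\item A Maurer--Cartan element can be transported along any isomorphism of its reduction.
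\item Any set of objects has a strictly unital minimal model, in which the differential vanishes modulo $\mm$. In particular $\Ext^i(X_{\bk},Y_{\bk})=0$ implies $\Ext^i(X,Y)=0$.
\item A curved functor which is quasi fully faithful modulo $\mm$ is so on flat objects, and a flat object lies in its image if its reduction does.
\end{enumerate}

Suppose now that $H^0\Tw(\mc A_{\bk})$ has a stability condition.
Let $X$ be a lattice and $F\to X_{\bk}\to Q$ a truncation triangle.
By (L1) and (L2) we can write $X=(F\oplus Q,\delta)$ in a minimal model.
The component of $\delta$ from $F$ to $Q$ has some valuation $s\in(0,\infty]$.
If $s=\infty$, then $X$ is an extension of lattices with reductions $F$ and $Q$.
Otherwise we conjugate $\delta$ by a diagonal matrix so as to divide this component by $t^s$ and multiply the opposite one by $t^s$.
We call the result the \textbf{elementary modification} of $X$, and $s$ its \textbf{length}.
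It is isomorphic to $X$ over $\bK$ and its reduction is a non-split extension $Q\to X'_{\bk}\to F$.
By Lemma~\ref{lem_strict} it has smaller mass.

\begin{prop}
\label{prop_langton}
Every lattice $X$ has a filtration in $\mc L(\mc A)_{\bK}$ whose factors are lattices $X^1,\ldots,X^r$ with non-zero semistable reductions of strictly decreasing phases.
Moreover $\sum[X^i_{\bk}]=[X_{\bk}]$ and $\sum m(X^i_{\bk})\leq m(X_{\bk})$.
Any triangulated subcategory which contains $X_{\bk}$ and is closed under HN factors contains the $X^i_{\bk}$.
\end{prop}

\begin{proof}
Apply elementary modifications, with $F$ the first HN factor, as long as possible.
This stops because the mass decreases in a finite set.
Then $F$ lifts to a sublattice, and we continue with the quotient, which has smaller mass.
Modifications do not increase the largest phase.
\end{proof}

\subsection{Two lemmas}
\label{subsec_two}

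\begin{lemma}
\label{lem_torsion}
Let $\mc E$ be a triangulated DG-category with a bounded t-structure and $W$ a lattice over $\mc E\otimes\bR/t^c$.
If $t^a\cdot1_W$ is null-homotopic, with $0<4a\leq c$, then $[W_{\bk}]$ is torsion in $K_0(\mc E)$.
\end{lemma}

\begin{proof}
Only finitely many exponents occur in $W$ and in the homotopy.
Apply to them a $\QQ$-linear map to $\QQ$ which changes each, and also $a$, by less than ten percent.
This gives a lattice over $\bk[s]/s^{3n}$, with the same reduction, on which $s^n$ is null-homotopic.
Regard $W_j:=W/s^j$ as an object of $\mc E$ and consider the triangle
\[
W_n\xrightarrow{\ \iota\ }W_{2n}\xrightarrow{\ q\ }W_n\xrightarrow{\ b\ }W_n[1].
\]
We have $b^2=0$ because $W_{3n}$ exists, and $\iota q=s^n=0$.
On cohomology objects $\ker b=\mathrm{im}\,q\subset\ker\iota=\mathrm{im}\,b$.
So $(H^\bullet(W_n),b)$ is exact and $n[W_{\bk}]=[W_n]=0$.
\end{proof}

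\begin{lemma}
\label{lem_shirshov}
Let $D_1,\ldots,D_k$ be operators on a finite-dimensional $\bK$-vector space $N$.
Suppose that for every $\eps>0$ there is an $\bR$-lattice in $N$ preserved by all $t^\eps D_j$.
Then there is an $\bR$-lattice preserved by all $D_j$.
\end{lemma}

\begin{proof}
The eigenvalues of any word in the $D_j$ have non-negative valuation, so every word is integral over $\bR$.
By Shirshov's theorem~\cite{procesi}, a finitely generated algebra with a polynomial identity in which all words in the generators are integral is a finite module.
Apply this algebra to any lattice in $N$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Fukaya categories with weights}
\label{sec_fuk}

Our hypotheses are stated in Subsection~\ref{subsec_setup}.
In Subsections~\ref{subsec_weights} and~\ref{subsec_arcs} we recall the categories of~\cite{hks}, allowing area to be concentrated at points.
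Subsection~\ref{subsec_collapse} explains how to push an object onto a nearby graph.
Subsection~\ref{subsec_spectral} treats morphisms between spectral networks.

\subsection{Surfaces and families}
\label{subsec_setup}

Let $S$ be a compact connected oriented surface, $M\subset S$ a finite set, and $\omega$ an area form.
We assume that $S\setminus M$ has a flat structure with transition maps $z\mapsto\zeta z+c$, $\zeta^6=1$.
Interior marked points are conical of angle $\geq\pi$, and boundary marked points are corners of any finite positive angle.
The components of $\partial S\setminus M$, the \textbf{sides}, are smooth up to their endpoints.

Fix a grading and a local system $\mc E$ of triangulated DG-categories on $S\setminus M$, with a map from $K_0(\mc E)$ to a local system $\Gamma$ of free abelian groups of finite rank.
We model $\mc E$ by a strict action of the fundamental group.
Categories with coefficients are defined on the universal cover, followed by passage to the orbit category, and parallel transport is omitted from the notation.

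A holomorphic family of stability conditions~\cite[Section 4.2]{hks} gives a stability condition $\sigma_{p,v}$ for each graded tangent vector $v$ at $p$.
Its central charge $Z_{p,v}$ is the value on $v$ of a holomorphic 1-form $Z$ with coefficients in $\Hom(\Gamma,\CC)$, and rotating $v$ by $\pi\theta$ raises phases by $\theta$.
We require that the family extends holomorphically across the sides, and that on each narrow sector at a marked point it extends to a full disk in the flat coordinate.
By compactness the support property holds uniformly, and in flat coordinates
\begin{equation}
\label{lipschitz}
\text{the slicings of $\sigma_{p,v}$ and $\sigma_{q,v}$ are at distance at most $C|p-q|$.}
\end{equation}

\begin{df}
\label{def_convex}
The boundary is \textbf{strictly convex} if there is $c>0$ such that for every side $\ell(s)$, parametrized by length with $S$ on the left,
$\frac{d}{ds}\arg Z_{\ell(s),\ell'(s)}(E)\geq c$
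whenever $E$ is semistable at $\ell(s)$.
\end{df}

This derivative is the curvature of $\ell$ plus $\im(\ell'\,\partial_zZ(E)/Z(E))$.
The condition persists for nearby curves, because an object which is semistable at a nearby point has HN factors of almost equal phases at $\ell(s)$.

In the situation of Theorem~\ref{thm_intro}, where the family is defined on a neighbourhood of all of $S$, a suitable flat structure always exists.
If $\partial S\neq\emptyset$, use an immersion into $\CC$~\cite{gn}.
If $S$ is closed and $\mc E\neq0$, then $S$ is a torus.
Indeed, the least mass of a non-zero object for $\sigma_{p,v}$ is a conformal metric.
It is attained by a stable object, which remains stable nearby, so its logarithm is superharmonic and $\chi(S)\geq0$.
On the sphere the monodromy condition for a schober would make $[4]$ the identity.

\subsection{Weighted graphs}
\label{subsec_weights}

A \textbf{graph} is a finite embedded graph whose edges are real analytic up to and including their endpoints, and which meets $M$ only in vertices.
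A union of two graphs is a graph.
Edges may be tangent at a vertex.
A \textbf{corner} is a pair of half-edges at a vertex which are consecutive in counterclockwise order within $S$, and a \textbf{path} is a concatenation of corners at one vertex.
A \textbf{weight} $\mu$ assigns a number in $[0,\infty]$ to each face and each vertex, with value $\infty$ at marked points and on the boundary. We put $t^\infty=0$.

The curved $A_\infty$-category $\mc A_G(\mu)$ is defined as in~\cite[Section 3.2]{hks}.
Its objects are the graded edges, its morphisms are spanned by paths and identities, and paths are multiplied by concatenation.
Each immersed polygon contributes to the structure maps with coefficient $t^a$, where $a$ is the total weight of the faces and points which it covers.
Each end of an edge at a vertex $v$ contributes $t^{\mu(v)}$ times the full loop around $v$ to the curvature.
The proof of the $A_\infty$-relations in~\cite{hks} applies, since the terms cancelled there have equal weights.
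Subdividing an edge by a vertex of weight zero gives a quasi fully faithful functor~\cite[Section 3.4]{hks}.

Write $\omega$ for the weight given by area on faces and by zero on unmarked interior vertices.
Flat twisted complexes over $\mc E\otimes\mc A_G(\omega)$ form the category $\mc F_G$ of~\cite{hks}.
The objects of $\mc E$ on the edges are the \textbf{labels}.
The part of $\delta$ which involves no paths is its \textbf{internal} part.
We allow it to be strictly triangular, rather than zero, modulo $\mm$. This adds no objects up to isomorphism, since $\mc E$ is triangulated.
The category $\mc F(S,M;\mc E)$ is the union of the $\mc F_G$ over graphs which meet $\partial S$ only in $M$.
If all vertices have positive weight, we put $\mc L_G(\mu):=\mc L(\mc E\otimes\mc A_G(\mu))$.

A real function $w$ on corners extends additively to paths. Put
\[
\mu^w(v):=\mu(v)+\sum_{a\text{ at }v}w(a),\qquad \mu^w(F):=\mu(F)-\sum_{a\text{ in }F}w(a),
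\]
the sums being over corners.
The substitution $a\mapsto t^{w(a)}a$ transforms the structure maps for $\mu$ into those for $\mu^w$.
For $w\geq0$ and $\mu^w\geq 0$ it is a strict functor, which we call \textbf{rescaling}.

By homotopy transfer we may replace the morphism complexes of $\mc E$ by their cohomology.
We call this the \textbf{minimal form} of $\mc E\otimes\mc A_G(\mu)$. It is compatible with rescaling.
If $f\otimes a$ is a non-zero morphism of degree $d$ in the minimal form, from a label $E$ to a label $E'$, and $a$ is a path of angle $\pi\theta$ or an identity, then
\begin{equation}
\label{degree}
\phi^-(E)+\theta\leq\phi^+(E')+d.
\end{equation}
Here $\phi^\pm$ are the extreme phases at the vertex, in the directions of the respective edges.
In particular the minimal form has morphism spaces of finite rank in each degree.
Rescaling by a small constant $w_0>0$ is therefore bijective on them over $\bK$, and gives a fully faithful exact functor
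\begin{equation}
\label{overconv}
(\mc F_G)_{\bK}\longrightarrow\mc L_G(\omega^{w_0})_{\bK}.
\end{equation}

\subsection{Arcs and slices}
\label{subsec_arcs}

An \textbf{atomic weight} is a finite set of interior points, the \textit{atoms}, with positive weights. It includes the interior marked points, with weight $\infty$.
An \textbf{arc} is an embedded curve which ends at atoms or on the boundary and otherwise avoids the atoms.
For a finite family of arcs in general position, make the crossings into vertices of weight zero and subdivide.
The arcs then form a curved $A_\infty$-category whose curvature vanishes modulo $\mm$, so we can speak of lattices built from them.
Adding arcs enlarges this category fully faithfully.
The category depends on the atoms in a complementary region of the arcs only through their total weight.

Modulo $\mm$ only polygons which cover no atom survive, and we obtain arcs in the topological Fukaya category of the surface punctured at the atoms.
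We use the following properties of that category, see~\cite[Section 3]{hkk} and~\cite{dk}, and~\cite{vdk,mamaev} for related treatments of crossings and coefficients.
\begin{enumerate}[({A}1)]
\item A crossing contributes one generator to the morphisms in each direction. Their degrees add up to $1$, and products count polygons.
\item For a triangulation whose vertices are the atoms and the boundary endpoints, the category is generated by the edges. Up to Morita equivalence it is the homotopy colimit of the categories of the triangles, glued along the interior edges.
\item An arc is an iterated extension of the arcs which form the other sides of an immersed polygon without interior atoms.
\end{enumerate}

Let $X$ be a lattice and $b$ a graded arc whose endpoints have weight $\geq c$ and are not endpoints of arcs of $X$.
Modulo $t^c$ the curvature of $b$ vanishes, so $E\mapsto\Hom(E\otimes b,X)$ is a module over $\mc E$.
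By (A1) its reduction is represented by an iterated extension of the shifted labels at the crossings with $b$.
By (L3) the module is represented by a lattice $X(b)$ over $\mc E\otimes\bR/t^c$, the \textbf{slice} of $X$ along $b$.
The same polygons compute morphisms in the other direction, so
\begin{equation}
\label{slice}
\Hom(E\otimes b,X_{\bk})=\Hom(E,X(b)_{\bk}),\qquad\Hom(X_{\bk},E\otimes b)=\Hom(X(b)_{\bk}[1],E).
\end{equation}
If $b$ bounds a monogon of weight $a$, then its corner acts as a null-homotopy of $t^a$ on $X(b)$.
If $b$ and $b'$ bound a bigon of weight $a$ and are graded compatibly, then its corners give maps $X(b)\to X(b')\to X(b)$ with composition homotopic to $\pm t^a$.

\subsection{Collapsing onto a graph}
\label{subsec_collapse}

Let $G$ be the 1-skeleton of a regular cell decomposition of the surface with $M$ among its vertices. Its boundary edges are pushed slightly inward.
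Choose a point $p_F$ in each 2-cell and dual arcs $e^\vee$, which end on the boundary if $e$ is a boundary edge.
The graph $G\cup G^\vee$ has one quadrilateral for each corner of $G$.
Consider an atomic weight $\mu$ which is positive at every $p_F$ and on every quadrilateral, and may also have atoms at vertices of $G$.
Let $\bar\mu$ be obtained by moving the weight of each quadrilateral to its vertex in $G$.

The category $\mc D=\mc E\otimes\mc A_{G^\vee}$ is the same for $\mu$ and $\bar\mu$.
A lattice $X$ for either weight defines a $\mc D$-module $\Hom(-,X)$, by the curved Yoneda functor~\cite{ddl}.

\begin{prop}
\label{prop_collapse}
The Yoneda functor from $\mc L_G(\bar\mu)$ to $\mc D$-modules is quasi fully faithful.
Its image contains the module of a lattice $X$ for $\mu$ in the following cases.
\begin{enumerate}[(1)]
\item Each arc of $X$ avoids the vertices of $G^\vee$ and crosses $G^\vee$ at most once.
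\item Each arc of $X$ is a union of edges of $G$. In this case the preimage is obtained from $X$ by subdividing and rescaling by the weights of the quadrilaterals.
\end{enumerate}
\end{prop}

\begin{proof}
By (L3), full faithfulness and (1) can be checked modulo $\mm$.
Every cell of $G^\vee$ has positive weight or meets the boundary, so $\mc A_{G^\vee}$ reduces to a path category with quadratic monomial relations.
Its arrows are the corners of $G^\vee$, and its relations are the pairs of consecutive corners of a cell.
The $\Ext$-algebra of the simple modules $S_e$ over such a category is the path category on the dual arrows with the complementary relations.
This is the reduction of $\mc A_G(\bar\mu)$.

The edge $e$ crosses only $e^\vee$, so its module is $S_e$.
A corner of $G$ acts through its quadrilateral, which has weight zero for $\bar\mu$, and therefore maps to the dual arrow up to sign.
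Hence the Yoneda functor induces the above isomorphism.
This remains true with coefficients, since by \eqref{degree} only finitely many paths contribute in each degree.
In case (1) every labelled arc of $X$ gives zero or a module $E\otimes S_e$, so the reduction of $X$ gives an iterated extension of such modules.

In case (2) the rescaling is a strict functor on the category of $G\cup G^\vee$ which does not change the paths at the crossings or at the $p_F$. So it does not change the module.
\end{proof}

If all $p_F$ have weight $\geq c$ and $Y\in\mc L_G(\bar\mu)$, then the slice $Y(e^\vee)$ is the label of $e$ with the internal part of $\delta$, modulo $t^c$. This is because every polygon of $G$ covers a face.

\subsection{Spectral networks}
\label{subsec_spectral}

\begin{df}
An object of $\mc F_G$ or $\mc L_G(\mu)$ is \textbf{spectral of phase $\phi$} if each label is $\sigma_{p,v}$-semistable of phase $\phi$ at every interior point $p$ of its edge, where $v$ is the graded tangent vector.
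Spectral objects of $\mc F_G$ are \textbf{spectral networks}.
\end{df}

Let $e$ be an edge along which $Z_{p,v}(\gamma)\in e^{\pi i\phi}\RR_{>0}$.
Only finitely many classes $\gamma'$ can be classes of semistable objects of mass at most $|Z_{p,v}(\gamma)|$ at a point of $e$.
We call $e$ \textbf{wall-free} for $\gamma$ if, for each of these, the analytic function $\im(Z(\gamma')/Z(\gamma))$ vanishes either everywhere or nowhere on the interior of $e$.
This can be arranged by a finite subdivision.

\begin{lemma}
\label{lem_wallfree}
If $e$ is wall-free for $\gamma$ and an object of class $\gamma$ is semistable of phase $\phi$ at one interior point, then its stable factors are stable of phase $\phi$ at all interior points.
\end{lemma}

\begin{proof}
A factor $E$ has phase $\phi$ as long as it is stable.
At a first interior point where it ceases to be stable it is strictly semistable.
Its own stable factors then remain stable of phase $\phi$ on a neighbourhood of that point, so $E$ is not stable there either. This is a contradiction.
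\end{proof}

By (L1), a spectral object can thus be put, after subdivision, in \textbf{stable form}.
This means that we use the minimal form, that the label of $e$ is $\bigoplus_EN_{e,E}\otimes E$, where $E$ runs through fixed representatives of the objects which are stable of phase $\phi$ along $e$, and that the $N_{e,E}$ are free $\bR$-modules of finite total rank.

\begin{prop}
\label{prop_hom}
Let $Y,Y'$ be spectral of phases $\phi,\phi'$ and in stable form.
If $\phi>\phi'$, then $\Hom^{\leq0}(Y,Y')=0$.
If $\phi=\phi'$, then
\[
\Hom^{<0}(Y,Y')=0,\qquad\Hom^0(Y,Y')=\bigoplus_{e,E}\Hom_{\bR}(N_{e,E},N'_{e,E}),
\]
and $g\in\Hom^0$ is closed if and only if $g\delta=\delta'g$.
\end{prop}

\begin{proof}
By \eqref{degree} and strict unitality it suffices to exclude degree zero morphisms along a path of angle zero when $\phi=\phi'$.
Such a path joins tangent edges $y=y_1(x)$ and $y=y_2(x)$, $x\geq0$, with $y_2-y_1\sim cx^k$, $c>0$.
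Grade them compatibly, and let $E_1,E_2$ be the labels.
The directions of the edges differ by a positive quantity of order $x^{k-1}$, while the points $(x,y_1)$ and $(x,y_2)$ are at distance of order $x^k$.
By \eqref{lipschitz}, for small $x$ all phases of $E_2$ are less than the phase of $E_1$ in the stability condition attached to the first edge at $(x,y_1)$.
Hence $\Hom(E_1,E_2)=0$.
\end{proof}

An isomorphism over $\bK$ is therefore an isomorphism of the spaces $N_{e,E}\otimes\bK$. This proves uniqueness.

\begin{theorem}
\label{thm_unique}
Non-zero spectral networks which are isomorphic over $\bK$ have the same phase and the same support, and their labels have the same stable factors.
A non-zero spectral network is non-zero over $\bK$.
\end{theorem}

The next consequence will allow us to correct small errors in the areas.

\begin{prop}
\label{prop_closed}
Let $w_n\to0$ be functions on the corners of $G$, and let $Y_n\in\mc L_G(\omega^{w_n})$ be spectral of phase $\phi$ and in stable form.
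Suppose that the rescalings of the $Y_n$ are all isomorphic in $\mc L_G(\omega^{w_0})_{\bK}$.
Then they are isomorphic to the image under \eqref{overconv} of a spectral network with the same stable factors.
\end{prop}

\begin{proof}
By Proposition~\ref{prop_hom} we may regard the $Y_n$ as different $\bR$-lattices in one space $N=\bigoplus N_{e,E}\otimes\bK$ with one Maurer--Cartan element.
Undo the rescaling by $w_0$ and write this element as a finite sum $\sum\xi_j\otimes D_j$, where the $\xi_j$ are basis morphisms of degree one and $D_j\in\mathrm{End}(N)$.
Since $w_n\to0$, Lemma~\ref{lem_shirshov} applies to the $D_j$ together with the projections to the summands of $N$.
We obtain a graded lattice preserved by all $D_j$.

Long words in the internal $D_j$ tend to zero, as one sees in $Y_1$.
So these operators are simultaneously strictly triangular modulo $\mm$ on the new lattice as well.
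We therefore have a twisted complex for the weight $\omega$.
Its Maurer--Cartan equation is, term by term, a conjugate of a rescaling of that of $Y_1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Stability conditions on the central fiber}
\label{sec_glue}

Let $\Delta$ be a triangulation of a surface as in Subsection~\ref{subsec_setup}, with $M$ among its vertices, whose triangles have diameter comparable to $h$ and are close to equilateral.
Convexity is not assumed.
Let $\mc C_\Delta$ be the topological Fukaya category of (A2), with coefficients in $\mc E$.
For a graded edge or short segment $e$ let $\sigma_e$ be the stability condition with central charge $Z_e=\int_eZ$ which is within $O(h)$ of $\sigma_{p,v}$, where $p\in e$ and $v$ is the vector joining the endpoints.

The goal of this section is a stability condition on $\mc C_\Delta$ which extends the $\sigma_e$.
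Subsection~\ref{subsec_triangle} treats one triangle.
In Subsection~\ref{subsec_lax} the triangles are joined by strips, which are shrunk to nothing in Subsections~\ref{subsec_massless} and~\ref{subsec_limit}.
Subsection~\ref{subsec_straight} shows that longer straight segments are also semistable.

\subsection{One triangle}
\label{subsec_triangle}

The category $\mc B_T$ of a triangle is the category of morphisms in $\mc E$.
Each edge gives a fully faithful functor $i_e:\mc E\to\mc B_T$ with right and left adjoints $\sR_e,\sL_e$. Put
\[
\sC(X):=\Cone\Big(\bigoplus_ei_e\sR_eX\to X\Big).
\]
For suitable gradings the edges form an exact triangle $i_1\to i_2\to i_3$, and $\sC$ sends $i_1,i_2,i_3$ to $i_3,i_1[1],i_2[1]$.
It is an autoequivalence with inverse $Y\mapsto\fib(Y\to\bigoplus i_e\sL_eY)$.

\begin{prop}
\label{prop_triangle}
Let $\eta=1/100$. If $T$ is small enough and close enough to equilateral, then $\mc B_T$ has a stability condition with the following properties.
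\begin{enumerate}[(1)]
\item Each $i_e$ preserves central charges and phases.
\item Each $X$ is an extension of two objects of the form $i_eE$ of total mass at most $3m(X)$.
For $e\neq e'$ the functor $\sR_ei_{e'}$ is zero or lowers phases by $1/3$, up to an error $\eta$.
\item The functors $\sC^{\pm1}$ shift phases by $\pm2/3$, up to an error $\eta$, and multiply masses by at most $1+\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
First take a single stability condition on $\mc E$.
Write objects as $(V\to X)$, so that $i_1E=(E[-1]\to0)$, $i_2E=(0\to E)$, and $i_3E=(E=E)$.
For $1/3\leq\alpha\leq1$ put $\beta=(1-\alpha)/2$ and $Z_\alpha=Z(X)-e^{-\pi i\alpha}Z(V)$.
For $\alpha=1$ we get a stability condition by calling $(V\to X)$ semistable if $V$ and $X$ are semistable of the same phase.
We claim that it deforms down to $\alpha=1/3$, with $i_1,i_2,i_3$ shifting phases by $-\alpha,0,\beta$.

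Suppose that this holds at $\alpha$ and that $(V\to X)$ is semistable of phase $0$.
The functor $X$ is right adjoint to $i_2$ and left adjoint to $i_3$. The functor $V$ is right adjoint to $i_3$, and $V[1]$ is left adjoint to $i_1$.
Hence $X\in[-\beta,0]$ and $V\in[-2\beta,-\beta]$.
All terms of $Z_\alpha$ then have phases in $[-\beta,\beta]$, so $m(X)+m(V)\leq2|Z_\alpha|$.
This is a uniform support property, and the claim is closed in $\alpha$.
The functors $X$ and $V$ have width $<1$ also for nearby $\alpha$, so by Lemma~\ref{lem_width} the claim persists for $i_1$ and $i_2$.
Then $\Cone(V\to X)$, which is left adjoint to $i_2$ and right adjoint to $i_1$, has width $\leq\alpha$.
Its kernel is the image of $i_3$, so the claim persists for $i_3$.

At $\alpha=1/3$ the functor $\sC$ multiplies central charges by $e^{2\pi i/3}$ and shifts the phases of the three edges by $2/3$.
A semistable object of phase $0$ is an extension of edge objects in $[-1/3,1/3]$.
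So the slicing transported by $\sC$ is within $1/3$ of the shifted slicing, and the two are equal.

The actual central charge, given by the $Z_e$, is well defined by Cauchy's theorem and is a small deformation of this one.
Statements (2) and (3) follow, and (1) follows from Lemma~\ref{lem_width}.
\end{proof}

From now on all triangles of $\Delta$ are assumed to satisfy this proposition.

\subsection{Joining triangles by strips}
\label{subsec_lax}

Let $\widetilde{\mc C}$ be the category of tuples $A=(X_T,V_e)$, with $X_T\in\mc B_T$ for each triangle, $V_e\in\mc E$ for each interior edge, and maps $i_eV_e\to X_T$ for $e\subset T$.
We set $V_e=0$ on boundary edges, and write $T,T'$ for the two triangles at an interior edge $e$.
Define
\begin{gather*}
Y_T:=\Cone\Big(\bigoplus_{e\subset T}i_eV_e\to X_T\Big),\\
W_{e,T}:=\Cone(V_e\to\sR_eX_T),\qquad U_{e,T}:=\fib(\sL_eY_T\to V_e[1]).
\end{gather*}
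The octahedral axiom gives exact triangles
\begin{equation}
\label{octa}
\bigoplus_ei_eW_{e,T}\to Y_T\to\sC X_T,\qquad\sC^{-1}Y_T\to X_T\to\bigoplus_ei_eU_{e,T}.
\end{equation}
For $0\leq\alpha\leq1$ put
\[
Z_\alpha(A):=\sum_TZ(X_T)-e^{-\pi i\alpha}\sum_eZ_e(V_e),\qquad\beta:=\frac{1-\alpha}2,\qquad\alpha':=\frac1\pi\arg(2-e^{-\pi i\alpha})\in[0,1/6].
\]
Geometrically, a parallelogram has been inserted along each interior edge, and it degenerates to the edge as $\alpha\to0$.
The triangles, and the short sides and diagonals of the parallelograms, give the following fully faithful functors to $\widetilde{\mc C}$. Components which are not listed are zero.

\begin{center}
\small
\begin{tabular}{c|c|c|c|c}
functor & components & shift & right adjoint & left adjoint\\
\hline
$t_T(X)$ & $X_T=X$ & $0$ & $X_T$ & $Y_T$\\
$d_e(E)$ & $V_e=E[-1]$ & $-\alpha$ & $\Cone(V_e\to\sR_eX_T\oplus\sR_eX_{T'})$ & $V_e[1]$\\
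$f_{e,T}(E)$ & $V_e=E$, $X_T=i_eE$ & $\beta$ & $W_{e,T'}[-1]$ & $U_{e,T}$\\
$g_e(E)$ & $V_e=E$, $X_T=X_{T'}=i_eE$ & $\alpha'$ & $V_e$ & $\Cone(V_e\to U_{e,T}\oplus U_{e,T'})$
\end{tabular}
\end{center}

The category $\widetilde{\mc C}$ is the lax colimit of the diagram in (A2), and the homotopy colimit is obtained from it by killing the cones $f_{e,T}(E)$ of the maps $d_e(E)\to t_T(i_eE)$.
Thus
\[
\Pi:\widetilde{\mc C}\longrightarrow\mc C_\Delta
\]
is the Verdier quotient by these objects, and $\Pi d_e(E)\cong\Pi g_e(E)\cong E\otimes e$.

\begin{prop}
\label{prop_lax}
There is a path of stability conditions $\tau_\alpha$ on $\widetilde{\mc C}$, $0<\alpha\leq1$, with central charges $Z_\alpha$, for which the four functors shift phases as in the table.
For $\alpha\leq1/4$ the slicings depend on $\alpha$ in a Lipschitz way.
\end{prop}

\begin{proof}
For $\alpha=1$ call $A$ semistable of phase $\phi$ if all $X_T$ and $V_e$ are.
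Truncating componentwise gives HN filtrations.

Suppose that the path exists on $[\alpha,1]$ and that $t_T$ and $d_e$ shift phases as stated.
Let $A$ be $\tau_\alpha$-semistable of phase $0$.
The first two rows of the table give $X_T\leq0\leq Y_T$ and $V_e\geq\alpha-1$.
They also exhibit $V_e$ as an extension of $\sR_eX_T\oplus\sR_eX_{T'}\leq0$ and an object $\leq\alpha-1$.
Using the triangle defining $Y_T$ we get
\begin{equation}
\label{ranges}
X_T,V_e\in[\alpha-1,0],\qquad Y_T\in[0,1].
\end{equation}
The images of $t_T$ and $d_e$ are intersections of kernels of the functors $X_T$ and $V_e$, which have width $<1$.
By Lemma~\ref{lem_width} our assumption is therefore open in $\alpha$.
The images of $f_{e,T}$ and $g_e$ are intersections of kernels of $X_T$, $V_e$, and $Y_T$, which have width $\leq1$.
So these two functors also shift phases as stated, by continuity from $\alpha=1$.
In particular
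\begin{equation}
\label{WU}
W_{e,T}\leq1-\beta,\qquad U_{e,T}\geq-\beta.
\end{equation}
For boundary edges this holds by \eqref{ranges}.

It remains to prove the support property, locally uniformly for $0<\alpha<1$.
Let $\lambda(z):=\im(e^{\pi i\beta}z)$ and, for a given $T$,
\[
x^+:=r_{-\beta}(X_T),\quad x^-:=r_{-\beta-1}(X_T),\quad y^+:=r_{-\beta}(Y_T),\quad y^-:=r_{1-\beta}(Y_T).
\]
Put
\[
c_T:=x^++x^-+y^++y^-,\qquad\rho_T:=\lambda\big(Z(X_T)+Z(Y_T)\big)=x^+-x^-+y^+-y^-.
\]
Let $I:=-\sum\im Z(X_T)\geq0$.
Since $2\sum Z_e(V_e)=\sum Z(X_T)-\sum Z(Y_T)$, we have
\begin{equation}
\label{identity}
\re\big(e^{\pi i\alpha/2}Z_\alpha(A)\big)=2\sin(\pi\alpha/2)\,I+\frac12\sum_T\rho_T.
\end{equation}

By \eqref{octa} and \eqref{WU}, $y^-\leq r_{1-\beta}(\sC X_T)$.
An HN factor of $X_T$ of mass $m$ and phase $u-\beta$, where $u\leq1/2$, contributes to the right side only if $u>1/3-\eta$, and then at most $(1+\eta)m\sin\pi(u-1/3+\eta)$.
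It contributes $m\sin\pi u$ to $x^+$.
The ratio is largest at $u=1/2$, and we get $y^-\leq0.6\,x^+$.

In the same way $x^-\leq r_{-\beta-1}(\sC^{-1}Y_T)$.
A factor of $Y_T$ of phase $u-\beta$, where $u\geq\beta$, contributes only if $u<2/3+\eta$.
If $\alpha\leq1/4$, then $u\geq3/8$ and the contribution is at most $(1+\eta)m\sin\pi(2/3+\eta-u)\leq0.9\,m\sin\pi u$.
So $x^-\leq0.9\,y^+$, and
\begin{equation}
\label{positivity}
\rho_T\geq c_T/20\qquad\text{for }\alpha\leq1/4.
\end{equation}
For $\alpha\geq1/4$ we use instead that $x^-\leq-\im Z(X_T)/(2\sin(\pi\alpha/2))$ by \eqref{ranges}, the worst phase being $\alpha-1$.
Since $\sin^2(\pi/8)>1/8$, the first term of \eqref{identity} absorbs the $x^-$ with room to spare.

In both cases $I+\sum x^+\leq C(\alpha)|Z_\alpha(A)|$.
By \eqref{ranges} this bounds $\sum m(X_T)$, then $|\sum Z_e(V_e)|$, and then $\sum m(V_e)$.
This proves the support property.

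Finally, the derivative of the phase of $Z_\alpha(A)$ with respect to $\alpha$ is $\sum\re Z(X_T)/|Z_\alpha(A)|-1$.
We have $\cos(\pi\alpha/2)\sum\re Z(X_T)=\sum(x^+-x^-)+\sin(\pi\alpha/2)I$.
For $\alpha\leq1/4$ the derivative is therefore bounded, by \eqref{identity} and \eqref{positivity}.
Applying this to the stable factors of an object bounds the Dini derivatives of its extreme phases.
\end{proof}

\subsection{Removing the massless part}
\label{subsec_massless}

The numbers $c_T$ do not see the part of $X_T$ of phase $-\beta$ or the part of $Y_T$ of phase $1-\beta$.
We show that what they miss is killed by $\Pi$.
In this subsection and the next, $C$ denotes absolute constants.

\begin{lemma}
\label{lem_flat}
Let $\alpha\leq1/50$ and let $A$ be $\tau_\alpha$-semistable of phase $0$.
There are exact triangles
\[
\bigoplus f_{e,T}(E_{e,T})\to A\to A^\flat,\qquad\bigoplus g_e(V_e^\flat)\to A^\flat\to\bigoplus t_T(Y_T^\flat)
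\]
with $m(Y_T^\flat)\leq Cc_T$, and with $m(V_e^\flat)$ and $|\lambda(Z_e(E_{e,T}))|$ at most $C(c_T+c_{T'})$.
\end{lemma}

\begin{proof}
Let $E_{e,T}:=(W_{e,T'})_{>0}[-1]$, which lies in $(-1,-\beta]$. The first map comes from the adjunction.
Let $V_e^\flat$ and $Y_T^\flat$ be the values of $V_e$ and $Y_T$ on its cone $A^\flat$. The second triangle is then tautological.
Since $W_{e,T}\leq0$ for boundary edges, we have exact triangles
\begin{equation}
\label{yflat}
\bigoplus_ei_e(W_{e,T})_{>0}\to Y_T\to Y_T^\flat,\qquad\bigoplus_ei_e(W_{e,T})_{\leq0}\to Y_T^\flat\to\sC X_T.
\end{equation}
By \eqref{tail}, the first bounds the mass of $(Y_T^\flat)_{\leq0.3}$ in terms of that of $(Y_T)_{\leq0.4}$.
The second bounds the mass of $(Y_T^\flat)_{>0.3}$ in terms of that of $(\sC X_T)_{>0.25}$, hence of $(X_T)_{>-0.43}$.
Since $0.49\leq\beta\leq0.5$, both are at most $Cc_T$. So $m(Y_T^\flat)\leq Cc_T$.

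The first triangle in \eqref{yflat} also gives
$|\lambda(Z_e(E_{e,T'}))|=r_{-\beta}(E_{e,T'}[1])\leq y^++m(Y_T^\flat)$.
Moreover $r_{-\beta}(V_e)\leq x^++y^-$.
As $V_e^\flat$ is an extension of $V_e$, $E_{e,T}[1]$, and $E_{e,T'}[1]$, this bounds $r_{-\beta}(V_e^\flat)$, and hence the mass of the part of $V_e^\flat$ in $[-1/4,1/4]$.

For the rest, let $B=\bigoplus g_e(V_e^\flat)$.
It is an iterated extension of $A$, the objects $f_{e,T}(E_{e,T})[1]$, and the objects $t_T(Y_T^\flat)[-1]$.
Apply the right adjoint of $d_e$.
Its value on $B$ has $V_e^\flat$ as a summand.
Its value on $A$ is $\leq\alpha$.
Its value on $f_{e',T}(E_{e',T})[1]$ is zero or $\sR_ei_{e'}E_{e',T}[1]$ with $e'\neq e$, which is $\leq2/3-\beta+\eta<1/5$.
Its value on the remaining terms has mass at most $C(c_T+c_{T'})$.
By \eqref{tail} this bounds the mass of $(V_e^\flat)_{>1/4}$.

Similarly, the value on $B$ of the left adjoint of $g_e$ has $V_e^\flat$ as a summand.
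The objects $A$ and $f_{e',T}(E_{e',T})[1]$ are $\geq0$, so they are sent to objects $\geq-\alpha'\geq-1/6$.
This bounds the mass of $(V_e^\flat)_{\leq-1/4}$.
\end{proof}

The same holds for any phase after rotation.
Let $A$ be $\tau_\alpha$-semistable of phase $\psi$, with $\alpha$ small.
We have $2Z_0(A)=\sum(Z(X_T)+Z(Y_T))$, so \eqref{identity} and \eqref{positivity} give
\begin{equation}
\label{csum}
\sum c_T\leq40\min\big(|Z_\alpha(A)|,|Z_0(A)|\big).
\end{equation}
By the Lipschitz estimate, $A$ lies in $[\psi-C\alpha,\psi+C\alpha]$ for all smaller parameters, and $Z_0(A)$ lies in the corresponding sector.
Finally, there is $c_\Delta>0$ such that
\begin{equation}
\label{gap}
|Z_\alpha(A)|<c_\Delta\quad\Longrightarrow\quad\Pi A=0,
\end{equation}
because the masses of non-zero objects of $\mc E$ and $\mc B_T$ are bounded below, which forces $A^\flat=0$.

\subsection{Passage to the limit}
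\label{subsec_limit}

\begin{theorem}
\label{thm_glue}
The category $\mc C_\Delta$ has a stability condition for which every functor $E\mapsto E\otimes e$ preserves central charges and phases.
If $\Delta'\subset\Delta$ is a subsurface, then $\mc C_{\Delta'}\to\mc C_\Delta$ preserves phases.
\end{theorem}

\begin{proof}
Classes are taken in the group of cellular 1-chains with coefficients in $\Gamma$, modulo boundaries, and the central charge is $Z_0$.
The extreme $\tau_\alpha$-phases of an object converge as $\alpha\to0$.
Let $\mc Q[a,b]\subset\widetilde{\mc C}$ consist of the objects for which the limits lie in $[a,b]$.
Call an object of $\mc C_\Delta$ semistable of phase $\phi$ if it lies in $\Pi\mc Q[\phi-\eps,\phi+\eps]$ for every $\eps>0$.

Let $A\in\mc Q[a,a']$ and $B\in\mc Q[b',b]$ with $a>\theta>b$.
A morphism $\Pi A\to\Pi B$ is represented by maps $A\to B'\leftarrow B$, where the cone $N$ of the second is an iterated extension of objects $f_{e,T}(E)$.
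The $\tau_\alpha$-mass of $N$ tends to zero.
By \eqref{tail} so does that of $B'_{>\theta}$, which is therefore killed by $\Pi$ for small $\alpha$, by \eqref{gap}.
Since $A\to B'$ factors through it, the morphism is zero.

Now fix an object $\widetilde X$ of $\widetilde{\mc C}$.
Its $\tau_\alpha$-mass and phases stay bounded as $\alpha\to0$.
By \eqref{csum} and Lemma~\ref{lem_flat}, those HN factors which survive in $\mc C_\Delta$ have classes in a fixed finite set and have $Z_0\neq0$.
Their phases are thus within $C\alpha$ of a fixed finite set $\{\phi_i\}$.
Grouping them gives a filtration of $\Pi\widetilde X$ with factors in $\Pi\mc Q[\phi_i-C\alpha,\phi_i+C\alpha]$.
By the vanishing just proved it is independent of small $\alpha$, so it is an HN filtration.

The compatibility with $Z_0$ and the support property follow from \eqref{csum} and Lemma~\ref{lem_flat}.
Edges preserve phases because $t_Ti_e$ does.
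The category $\widetilde{\mc C}$ of $\Delta'$ is an intersection of kernels of functors $X_T$ and $V_e$.
It therefore inherits a path of stability conditions, which agrees with its own since it does so at $\alpha=1$.
\end{proof}

We also need local information about semistable objects.
A \textbf{presentation} of $X\in\mc C_\Delta$ is an expression as an iterated extension of objects $E\otimes e$ with $E\neq0$. Its \textbf{chain} is $\sum[E]\,e$.
For a set $D$ of triangles let $Z_D$ be the total central charge of the terms on edges of $D$, and let $\partial D$ be the set of triangles on either side of an edge separating $D$ from its complement.

\begin{prop}
\label{prop_local}
Let $X\in\mc C_\Delta$ be semistable of phase $\phi$ and let $\eps>0$.
There are a presentation of $X$ and numbers $c_T\geq0$ with $\sum c_T\leq C|Z(X)|$, such that the terms on an edge $e$ have total mass at most $C\sum_{T\supset e}c_T$, and such that for all $D$
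\begin{align}
\label{local1}
\sum_{T\in D}c_T&\leq40\re\big(e^{-\pi i\phi}Z_D\big)+C\sum_{T\in\partial D}c_T+\eps,\\
\label{local2}
|Z_D|+|Z(X)-Z_D|&\leq|Z(X)|+C\sum_{T\in\partial D}c_T+\eps.
\end{align}
\end{prop}

\begin{proof}
The object $X$ is an iterated extension of objects $\Pi A$, with $A$ semistable for $\tau_\alpha$, where $\alpha$ and the difference between $\phi$ and the phase of $A$ are as small as we like.
It suffices to treat one $A$, with an error which is an arbitrarily small multiple of $|Z_0(A)|$, and to add the results.
The presentation comes from Lemma~\ref{lem_flat} and Proposition~\ref{prop_triangle}(2).

The quantity $\rho_T$ is additive in $A$.
Each object $f_{e,T}(E_{e,T})$ contributes opposite amounts to $\rho_T$ and $\rho_{T'}$.
By Lemma~\ref{lem_flat}, $\sum_{T\in D}\rho_T$ therefore differs from $2\lambda(Z_D)$ by at most $C\sum_{\partial D}c_T$, if the phase is normalized to $0$.
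Now \eqref{positivity} gives \eqref{local1}.

Let $B$ be the sum of the $g_e(V_e^\flat)$ over the edges separating $D$ from its complement.
The cone of $B\to A^\flat$ is the direct sum of a part in $D$ and a part in the complement.
After applying $\Pi$, the sum of their masses is at most $m(\Pi A)+m(\Pi B)$.
Since $m(\Pi A)\leq(1+C\alpha)|Z_0(A)|$, this gives \eqref{local2}.
\end{proof}

\subsection{Convex corners and straight segments}
\label{subsec_straight}

Let $p$ be a boundary vertex and $b,b'$ the first and last edges at $p$, graded so that the path from $b$ to $b'$ has degree zero.
For any edge $e$, concatenation pairs $\Hom(b,e)$ perfectly with $\Hom(e,b')$.
So the right adjoint of $E\mapsto E\otimes b$ is the left adjoint of $E\mapsto E\otimes b'$.
We call it the \textbf{end functor} at $p$. It is an iterated extension of the labels ending at $p$.
If the angle at $p$ is $\pi\theta$, then by \eqref{lipschitz}
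\begin{equation}
\label{endwidth}
\text{the end functor at $p$ has width at most $\theta+O(h)$.}
\end{equation}
If the surface is a disk without interior vertices, then the kernel of the end functor is the category of the polygon with $p$ omitted.

\begin{prop}
\label{prop_straight}
Suppose that in some region $\Delta$ is the image of the equilateral lattice of mesh $h$ under a fixed diffeomorphism, up to errors $o(h)$.
Fix a primitive lattice vector.
For small $h$ and every segment $e$ in this region which is a translate of that vector, $E\mapsto E\otimes e$ preserves phases with respect to $\sigma_e$.
\end{prop}

\begin{proof}
Choose coordinates in which the edges are $(1,0),(0,1),(1,1)$ and $e$ joins $(0,0)$ to $(k,l)$, with $0\leq l\leq k$.
We use induction on $k$, the case $k=1$ being known.
The triangles crossed by $e$ form a polygon without interior vertices.
Its boundary consists of an upper chain through the points $(x,\lfloor lx/k\rfloor+1)$ and a lower chain through the points $(x,\lfloor lx/k\rfloor)$, $0<x<k$.
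By Theorem~\ref{thm_glue} an object of the category of this polygon is semistable if and only if its image in $\mc C_\Delta$ is.

As long as a chain has more than one intermediate vertex, omit one at which the polygon is strictly convex.
The angle there is less than $\pi$ by an amount independent of $h$.
By \eqref{endwidth} and Lemma~\ref{lem_width}, the category of the smaller polygon is closed under HN factors.
Its new side is primitive, since the omitted vertices lie outside the polygon, and has horizontal length $<k$.
So this side preserves phases by induction, and we can continue.

We reach a convex quadrilateral with diagonal $e$.
The objects $E\otimes e$ form the common kernel of the end functors at the other two vertices.
By (A3), $E\otimes e$ is an extension of copies of $E$ on the original upper chain, so its phases differ from those of $E$ by less than $1/2$.
Lemma~\ref{lem_width} finishes the proof.
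\end{proof}

\begin{coro}
\label{cor_test}
Let $b$ be a graded curve in this region which is a segment of rational direction in the lattice coordinates.
It is a limit of arcs $b_h$ such that $E\otimes b_h\in[\phi_1-o(1),\phi_2+o(1)]$ whenever $E\in[\phi_1,\phi_2]$ at every point of $b$. The error is uniform in $E$.
\end{coro}

\begin{proof}
Take a nearby concatenation of primitive segments, push it off its intermediate vertices to one side, and use (A3).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Calibrated cycles}
\label{sec_reg}

This section contains the regularity statement needed for limits of the chains above. It involves only the central charge.

By a \textbf{cycle} we mean a closed $\Gamma$-valued 1-current of finite mass on the complement of the marked points, extended by zero beyond the boundary.
Locally it is the jump of a $\Gamma$-valued function $u$ of bounded variation.
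It is carried by a rectifiable set with a unit tangent $v$ and a coefficient $\gamma$, the value of $u$ on the left minus the value on the right~\cite{afp}.
The cycle is \textbf{calibrated} of phase $\phi$ if for some constant $C$, almost everywhere,
\[
Z_{p,v}(\gamma)\in e^{\pi i\phi}\RR_{>0},\qquad\|\gamma\|\leq C|Z_{p,v}(\gamma)|.
\]

\begin{prop}
\label{prop_regular}
A calibrated cycle is supported on a graph in the sense of Subsection~\ref{subsec_weights}, with constant coefficient on each edge.
\end{prop}

\begin{proof}
Take $\phi=0$ and write $Z=Z_z\,dz$ in a flat coordinate $z=x+iy$.
Near a marked point we work on the universal cover of a punctured neighbourhood.
Let $h_\gamma=\im\int Z(\gamma)$. Where the coefficient is $\gamma$, the cycle is tangent to the level curves of $h_\gamma$.

\textit{Step 1: Bounded coefficients.}
Fix $p$, and let $\nu(r)$ be the integral of $|Z_z(\gamma)|$ over the part of the cycle within distance $r$ of $p$.
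The primitive $\xi=\int_p^zZ$ satisfies $|\xi(\gamma)|\leq(1+Cr)r|Z_z(\gamma)|$ at distance $r$.
Pairing the cycle with $d(\chi\xi)$, for radial cut-off functions $\chi$, gives $\nu\leq(1+Cr)r\nu'$.
So $(1+Cr)\nu(r)/r$ is non-decreasing as long as the ball contains no marked point other than $p$.
Applying this first at marked points and then at the others, we get $\nu(r)\leq Cr$ uniformly in $p$.
Hence $\gamma$ is bounded and takes finitely many values locally.

\textit{Step 2: Finitely many Lipschitz graphs.}
Put $p$ at the origin and rotate so that $\re Z_p(\gamma)\neq0$ for all coefficients which occur arbitrarily near $p$.
It suffices to treat a small rectangle $0<x<r$, $|y|<r'$, since finitely many such rectangles cover a punctured neighbourhood of $p$.
In the rectangle the cycle has bounded slope, and its upward jumps satisfy $\re Z_z(\gamma)\geq c\|\gamma\|$.
Thus $\re Z_p(u)$ increases along vertical lines and controls the variation of $u$ on them.
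For almost all $r'$, $u$ has bounded variation on the top and bottom sides.
So $u$ takes finitely many values.

The superlevel sets of $\re Z_p(u)$ have normals in a fixed cone about the vertical, so they are epigraphs of Lipschitz functions $y_1(x)\leq y_2(x)\leq\cdots$.
The support is the union of these finitely many graphs.
Almost everywhere $y_j'=-\partial_xh_\gamma/\partial_yh_\gamma$, where $\gamma$ is the jump at the point.

\textit{Step 3: No accumulation of vertices.}
A \textit{cluster} is a set of $N$ consecutive graphs over an open interval, disjoint from the other graphs, with a common limit at one end, the \textit{tip}.
We show by induction on $N$ that near the tip the graphs are analytic, up to and including the tip, and that any two are equal or disjoint.
This proves the proposition.

Place the tip at the origin with the interval on the right.
The function $u$ is constant just above and just below the cluster, with difference $\gamma_0$.
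After an analytic change of $y$, the level curve of $h_{\gamma_0}$ through the tip is $y=0$.
Let $J$ be the set of jumps which occur on sets of positive length arbitrarily near the tip, and shrink so that no others occur.
Let $k$ be the least order of vanishing of $\partial_xh_\gamma(x,0)$ for $\gamma\in J$.
If $k=\infty$, then $|y_j'|\leq C|y_j|$, all $y_j$ vanish, and we are done. This includes the case $N=1$.

Otherwise write $\partial_xh_\gamma(x,0)=-a(\gamma)x^k+\cdots$ and $\partial_yh_\gamma(0,0)=b(\gamma)>0$.
The functions $a,b$ are additive and $a(\gamma_0)=0$.
Gronwall's inequality gives $y_j=O(x^{k+1})$, so
\begin{equation}
\label{slope}
y_j'=\big(s(\gamma)+O(x)\big)x^k,\qquad s(\gamma):=a(\gamma)/b(\gamma).
\end{equation}
We call $s(\gamma)$ the leading slope. It is non-zero for some $\gamma\in J$.

Consider a maximal interval on which the $N$ graphs do not all meet.
By induction, the support over it is locally a finite graph.
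For each $x$, the vectors $(b(\gamma),a(\gamma))$ of the jumps, taken in upward order, form a polygonal path from $(0,0)$ to $(b(\gamma_0),0)$.
At a vertex the leading slopes, taken in upward order, are non-increasing on the left and non-decreasing on the right.
So a concave piece of the path is replaced by a convex piece with the same endpoints.
The path can thus only move down as $x$ increases, and it does move unless all edges at the vertex have the same leading slope.
There are finitely many possible paths.
Hence near each end of the interval every $y_j$ has constant leading slope.

If all graphs meet at both ends of the interval, then the path starts out convex and ends up concave.
It is then straight throughout, and all leading slopes over the interval vanish.
If there were points arbitrarily near the tip where all graphs meet, this would give $s=0$ on all of $J$.
So there are none, and each $y_j$ has constant leading slope near the tip.
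These slopes are not all zero, and since $a(\gamma_0)=0$ they are not all equal.
By \eqref{slope} the cluster splits into smaller clusters, and the induction is complete.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Existence of spectral networks}
\label{sec_main}

We now combine the previous sections. The first subsection states the main theorem and outlines its proof, and the last one lists what remains open.

\subsection{Outline}

The labels of an object $X$ of $\mc F(S,M;\mc E)$ define a relative cycle, and thus a class $[X]$ in $H_1(S,M;\Gamma)$ modulo torsion. Put $Z(X)=\int_{[X]}Z$.

\begin{theorem}
\label{thm_main}
Let $S,M,\omega,\mc E$ and the family of stability conditions be as in Subsection~\ref{subsec_setup}, with $\partial S$ empty or strictly convex.
Then $Z$ is the central charge of a stability condition on $\mc F(S,M;\mc E)_{\bK}$, with the support property with respect to $H_1(S,M;\Gamma)$, whose semistable objects of phase $\phi$ are the objects isomorphic to spectral networks of phase $\phi$.
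\end{theorem}

The theorem follows from the next statement.

\begin{prop}
\label{prop_main}
Every object $X$ has a filtration in $\mc F(S,M;\mc E)_{\bK}$ whose factors are spectral networks of strictly decreasing phases, with classes adding up to $[X]$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The vanishing of morphisms is Proposition~\ref{prop_hom}, and HN filtrations are given by Proposition~\ref{prop_main}.
If $X$ is zero over $\bK$, then its factors are zero by Theorem~\ref{thm_unique}, so $[X]=0$.
Since the class is additive on cones, it is defined on $K_0$ of the category over $\bK$.
For a non-zero spectral network the integrand of $Z(X)$ has constant phase and dominates the norm of the class of the label.
This gives both the compatibility of $Z$ with phases and the support property.
\end{proof}

Fix $X$, supported on a graph $G_0$ without loops. The proof of Proposition~\ref{prop_main} has four steps.
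\begin{enumerate}
\item We enlarge $S$ slightly, triangulate it, move the area to the vertices, and apply semistable reduction. (Subsection~\ref{subsec_discrete})
\item The semistable factors converge to calibrated cycles, which lie on a graph $G$. (Subsection~\ref{subsec_graph})
\item We collapse the factors onto $G$, make their labels semistable, and correct the areas. (Subsection~\ref{subsec_labels})
\item Convexity forces the resulting networks to lie in $S$. (Subsection~\ref{subsec_back})
\end{enumerate}

\subsection{Discretization}
\label{subsec_discrete}

Attach to each side of $S$ a collar with normal coordinates $(x,y)$, where $y\geq0$ is the distance from $S$.
Take it so thin that the family extends over it and that the curves $y=\mathrm{const}$ are strictly convex, and extend $\omega$.
Let $\kappa$ be a large constant, depending only on the family.

\begin{lemma}
\label{lem_mesh}
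There are a surface $S'\supset S$, a finite set $M'\supset M$ with $M'\setminus M\subset\partial S'$, and triangulations $\Delta_n$ of $S'$ of mesh $h\to0$ with the following properties.
\begin{enumerate}[(1)]
\item In each collar, $S'$ is given by $y\leq f(x)$, where $f$ is Lipschitz and vanishes only at $M$.
\item The components of $\partial S'\setminus M'$ are convex circular arcs of curvature $\kappa$.
\item The triangles satisfy Proposition~\ref{prop_triangle}, and the hypothesis of Proposition~\ref{prop_straight} holds locally in the interior of $S'\setminus M$.
\item The points of $M'$ and the vertices of $G_0$ are vertices of $\Delta_n$, and the edges of $G_0$ are in general position.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M_0$ consist of $M$ and the vertices of $G_0$.
The form $dz$ has a class in $H^1(S,M_0;\CC)$, with coefficients twisted by the holonomy, and the classes defined over $\QQ(e^{\pi i/3})$ are dense.
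Add to $dz$ a small closed form vanishing near $M_0$ to reach such a class.
The new flat structure is tiled by equilateral triangles of arbitrarily small size $\ell$, with $M_0$ among the vertices.

Take the union of the closed triangles which meet $S\setminus M$.
For small $\ell$ its boundary edges make an angle of at most about $\pi/3$ with the nearby side, which gives (1).
Let $M'$ consist of $M$ and its boundary vertices, and replace each boundary edge by a circular arc of curvature $\kappa$.
This is effected by a map which is smooth in the interior, fixes $M_0$, and differs from the identity by $O(\kappa\ell)$ in the Lipschitz norm.
Choose $\kappa\ell$ small.
The vertices of $\Delta_n$ are the images of those of the regular subdivisions, with the interior ones outside $M_0$ perturbed very slightly. Interior edges are taken to be straight.
\end{proof}

Rescale $X$ by the constant $h^2$.
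For each component $F$ of $S'\setminus G_0$, distribute what remains of $\omega(F)$ among the unmarked interior vertices of $\Delta_n$ in $F$, in proportion to the areas of their stars.
This gives an atomic weight $\mu_n$.
Its finite atoms have weights comparable to $h^2$ and converge weakly to $\omega$, and $X$ becomes a lattice $X_n$ for $\mu_n$.

By (A3) the reduction of $X_n$ has a presentation in $\mc C_{\Delta_n}$ with $O(1/h)$ terms, each of mass $O(h)$.
Its mass for the stability condition of Theorem~\ref{thm_glue} is therefore bounded.
Proposition~\ref{prop_langton} gives a filtration of $X_n$ over $\bK$ with factors $X_n^i$ whose reductions are semistable of bounded total mass.
Present them by Proposition~\ref{prop_local}, with $\eps=1/n$, and let $\Sigma_n^i$ be the chains.
By (L1) we may assume that $X_n^i$ is built from the edges in its presentation.
Each term has mass at least a constant times $h$, so there are $O(1/h)$ such edges.

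\begin{lemma}
The boundary of $\Sigma_n^i$ is supported on $M'$ for large $n$.
\end{lemma}

\begin{proof}
At a boundary vertex outside $M'$ the angle falls short of $\pi$ by about $\kappa h$.
For large $\kappa$ the end functor there has width $\leq1$, by \eqref{endwidth}.
It kills the reduction of $X_n$, hence that of $X_n^i$, by Lemma~\ref{lem_width} and Proposition~\ref{prop_langton}.

Let $p$ be an unmarked interior vertex.
Since $X_n^i$ uses only $O(1/h)$ edges, there is a disk disjoint from them and from $p$ of weight at least $4\mu_n(p)$.
Merge its atoms into one atom $q$, and let $b$ be a thin loop based at $q$ which encloses only the atom $p$.
Then $t^{\mu_n(p)}$ is null-homotopic on $X_n^i(b)$ modulo $t^{4\mu_n(p)}$.
By Lemma~\ref{lem_torsion} the class of this slice vanishes in $\Gamma$.
Up to sign, it is the boundary of $\Sigma_n^i$ at $p$.
\end{proof}

\subsection{The limit graph}
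\label{subsec_graph}

The cycles $\Sigma_n^i$ have bounded mass, so their classes in $H_1(S',M';\Gamma)$ lie in a finite set.
Their central charges are non-zero, so their number is bounded.
Pass to a subsequence along which this number, the classes, and the phases $\phi_1>\cdots>\phi_r$ are constant.
By compactness for functions of bounded variation we may assume that $\Sigma_n^i$ converges to a cycle $\Sigma^i$ of the same class.
We may also assume that the measures which give mass $c_T$ to the triangle $T$ converge to a measure $\mathfrak c^i$.

Apply \eqref{local1} and \eqref{local2} to the triangles in an open set whose boundary has $\mathfrak c^i$-measure zero, and pass to the limit.
The second inequality shows that $e^{-\pi i\phi_i}Z$ restricts to a positive measure on $\Sigma^i$.
The first shows that, away from $M'$, this measure dominates a multiple of $\mathfrak c^i$, which in turn dominates a multiple of the mass of $\Sigma^i$.
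So $\Sigma^i$ is calibrated, and it has the same support as $\mathfrak c^i$ away from $M'$.
By Proposition~\ref{prop_regular} this support is a graph $G^i$.
Its edges have curvature bounded independently of $\kappa$, so none of them lies in $\partial S'$.

\begin{lemma}
\label{lem_hausdorff}
After discarding summands which are zero objects, $X_n^i$ is built from edges at distance $o(1)$ from $G^i\cup M'$.
\end{lemma}

\begin{proof}
A connected union of edges of the presentation has mass at least a constant times its diameter.
Outside any neighbourhood of $G^i\cup M'$ the total mass tends to zero.
So, for a slowly shrinking neighbourhood, the connected components which leave it have diameter and total mass tending to zero.
Each component is a direct summand of the reduction of $X_n^i$, and is thus semistable.
On a small component $Z$ has a primitive which vanishes at the marked point, if there is one.
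Its central charge is therefore zero, and it is a zero object.
\end{proof}

Choose a regular cell decomposition of $S'$ whose 1-skeleton $G$ contains $G_0$, $M'$, and all $G^i$, and whose edges in $G^i$ are wall-free for the coefficients of $\Sigma^i$.

\subsection{Semistable labels}
\label{subsec_labels}

All the lattices $X_n$ and $X_n^i$ lie in a neighbourhood of $G$ whose width tends to zero.
We take this width much larger than $h$, and denote by $\eps_n\to0$ the total finite weight of the neighbourhood.
In each 2-cell $F$ of $G$ merge the remaining atoms into one point $p_F$.
This does not change the morphisms between our lattices.
The weights of the $p_F$ exceed some $c>0$ independent of $n$.
Atoms which happen to lie on $G\setminus(G_0\cup M)$ are counted in an adjacent face.

Choose dual arcs which cross the neighbourhood along straight segments, in positions to be specified below.
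By Proposition~\ref{prop_collapse} we obtain lattices $Y_n$ and $Y_n^i$ in $\mc L_G(\bar\mu_n)$ with the same slices along dual arcs as $X_n$ and $X_n^i$.
Over $\bK$, the object $Y_n$ has a filtration with factors $Y_n^i$.

\begin{lemma}
There are functions $w_n\to0$ on the corners of $G$ such that $\bar\mu_n=\omega^{w_n}$ and $Y_n$ is the rescaling by $w_n$ of the subdivision of $X$.
\end{lemma}

\begin{proof}
Put $h^2$ on one corner of $G$ inside each corner of $G_0$.
The resulting weights of the faces of $G$ differ from their $\mu_n$-weights by $o(1)$, and the differences add up to zero in each component of $S'\setminus G_0$.
Adding opposite amounts to two corners adjacent along an edge not in $G_0$ transfers weight across that edge, without affecting $X$ or the weights of vertices.
Such moves, of size $o(1)$, make the weights agree.
Finally add the weights of the quadrilaterals, as in Proposition~\ref{prop_collapse}(2).
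\end{proof}

\begin{lemma}
After a further rescaling of size $o(1)$, each $Y_n^i$ is isomorphic over $\bK$ to a spectral lattice of phase $\phi_i$ in stable form, with chain $\Sigma^i$.
\end{lemma}

\begin{proof}
Rescale by $\eps_n$, so that the reduction of $Y_n^i$ is the direct sum of its labelled edges.
By (L1) we can then replace each label by an isomorphic twisted complex.
If $e\not\subset G^i$, then $e^\vee$ misses $X_n^i$ by Lemma~\ref{lem_hausdorff}, and the label is zero.

Let $e\subset G^i$ have coefficient $\gamma$ and grading $\theta$ at an interior point $p$. We measure phases with $\sigma_{p,v}$.
By the support property there is $\delta>0$ such that every object of class $\gamma$ in $[\phi_i-\delta,\phi_i+\delta]$ is semistable.
Very near $p$ choose a band of segments perpendicular to $e$ and two short curves $b^+,b^-$ as in Corollary~\ref{cor_test}, all disjoint and each crossing $e$ once.
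Let the gradings of $b^+$ and $b^-$ be close to $\theta-\delta/2$ and $\theta-1+\delta/2$.

The terms of the presentations have bounded total mass. By averaging over the band we can choose $e^\vee$ in it, for all $i$ at once, so that the lattice $V:=X_n^i(e^\vee)$ has a reduction of mass bounded independently of $n$.
Its class is the jump across the neighbourhood of $e$, which is $\gamma$ for large $n$.

Let $V^\pm$ be the slices of $X_n^i$ along the arcs approximating $b^\pm$, prolonged to the endpoints of $e^\vee$.
The prolongation creates no crossings.
Since the reduction of $X_n^i$ is semistable of phase $\phi_i$, Corollary~\ref{cor_test} and \eqref{slice} give
\begin{equation}
\label{onesided}
V^+_{\bk}\leq\phi_i+\delta,\qquad V^-_{\bk}\geq\phi_i-\delta.
\end{equation}
Each of these arcs bounds with $e^\vee$ a bigon of weight at most $\eps_n$.
So, modulo $t^c$ and up to homotopy, multiplication by $t^d$ on $V$ factors through both $V^+$ and $V^-$, where $d=\eps_n$.

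Suppose that $F=(V_{\bk})_{>\phi_i+\delta}$ is non-zero, and let $s$ be the length of the corresponding elementary modification.
We claim that $s\leq d$.
Modulo $t^{\min(s,c)}$ the object $F$ lifts to a sublattice of $V$.
By \eqref{onesided} and (L2), every map from it to $V^+$ is null-homotopic.
Hence so is $t^d$ times its inclusion in $V$.
In the minimal model there are no maps of degree $-1$ from $F$ to $V$.
So $t^d$ vanishes modulo $t^{\min(s,c)}$, which proves the claim since $d<c$.
If instead $(V_{\bk})_{<\phi_i-\delta}\neq0$, the same argument applies to the projection onto this quotient, using $V^-$.

Since $V$ is the label of $e$ in $Y_n^i$ with its internal differential, we can perform the modification on $Y_n^i$, by conjugating with $t^s$ on the summand in question.
This lowers the valuations of the components along paths by at most $s$, which we repair by rescaling by $2s$.
The new $V$ has the same factorization property, with $d$ replaced by $2d$ and $c$ lowered by $O(d)$.
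Its mass has decreased in a finite set independent of $n$.
So the process stops after a bounded number of steps, with total rescaling $O(\eps_n)$.

At the end the label lies in $[\phi_i-\delta,\phi_i+\delta]$, so it is semistable at $p$.
By Lemma~\ref{lem_wallfree} its stable factors are stable along all of $e$.
The slices on other edges have not changed, so we can treat the edges one after another.
\end{proof}

Rescale everything to $\mc L_G(\omega^{w_0})_{\bK}$.
For each $n$ we have a filtration of the same object $X$ with spectral factors of phases $\phi_1>\cdots>\phi_r$.
By Proposition~\ref{prop_hom} such a filtration is unique, so the isomorphism class of the $i$-th factor does not depend on $n$.
By Proposition~\ref{prop_closed} it contains a spectral network $Y^i\in\mc F_G$ with chain $\Sigma^i$.
Since \eqref{overconv} is fully faithful, $X$ has a filtration in $(\mc F_G)_{\bK}$ with factors $Y^i$.

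\subsection{Return to the original surface}
\label{subsec_back}

It remains to show that the graphs $G^i$ meet the closed collars only in $M$.
Suppose otherwise, and choose a point $p\notin M$ of their union at which the coordinate $y$ of a collar is maximal.
Along an edge the argument of the central charge of the label is constant, whereas along the curve $y=y(p)$ it increases.
An edge tangent to this curve at $p$ would thus enter the region $y>y(p)$.
So $p$ is a vertex, and the edges of the $G^i$ leave it within a sector of angle $\pi a<\pi$.
By Lemma~\ref{lem_mesh}(1) this sector lies in $S'$.

If $p$ is interior to $S'$, then the outgoing coefficients $\gamma_j$ of $\Sigma^i$ at $p$ add up to zero.
This is impossible, because the numbers $Z_p(\gamma_j)$ lie in a sector of angle $\pi a$.

If $p\in\partial S'$, let $b$ be a small arc around $p$ with endpoints on the boundary.
Slices along $b$ are defined over $\bR$, and $X(b)=0$.
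The reduction of $Y^i(b)$ is built from the labels at $p$.
For a suitable direction at $p$ it therefore lies in $[\phi_i-a,\phi_i]$, and it is non-zero if $p\in G^i$.
Let $i$ be the first such index.
Over $\bK$, the object $Y^i(b)[1]$ is isomorphic to an iterated extension of the $Y^j(b)$ with $j>i$.
Since $\phi_i+1-a>\phi_j$, there are no non-zero morphisms from the former to the latter, by (L2).
So $Y^i(b)$ vanishes over $\bK$.
But its reduction has no self-extensions of degree $-1$, since $a<1$, and so by (L2) its identity is not torsion.
This is a contradiction.

The $Y^i$ are thus objects of $\mc F(S,M;\mc E)$.
Morphisms between them and $X$ are the same whether computed in $S$ or in $S'$, so the filtration exists in $\mc F(S,M;\mc E)_{\bK}$.
Their classes add up to $[X]$ by Proposition~\ref{prop_langton}, since adding marked points is injective on relative $H_1$.
This completes the proof of Proposition~\ref{prop_main} and of Theorem~\ref{thm_main}.
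\qed

\subsection{Further questions}

We have not treated non-compact surfaces, or boundaries which are only weakly convex.
A more substantial restriction is the absence of singular fibers, which is also part of the formulation in~\cite{hks}.
Near a singular fiber the support property degenerates, and both Proposition~\ref{prop_triangle} and the first step of Proposition~\ref{prop_regular} need a replacement.

\begin{prob}
Extend Theorem~\ref{thm_main} to schobers with singular fibers, in particular to those attached to branched spectral curves.
\end{prob}

Our construction reaches the spectral network through discrete modifications.

\begin{prob}
Show that the mass-decreasing flow proposed in~\cite{hkkp} exists and converges to the networks constructed here.
\end{prob}

\begin{thebibliography}{99}
\small

\bibitem{aa} W.~K. Allard and F.~J. Almgren, Jr. The structure of stationary one dimensional varifolds with positive density. \textit{Invent. Math.} 34 (1976).

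\bibitem{afp} L.~Ambrosio, N.~Fusco, and D.~Pallara. \textit{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.

\bibitem{alt} A.~Aravena, P.~Liu, and J.~Tevelev. Gepner stability conditions on hypersurface categories. arXiv:2611.05350.

\bibitem{bayer} A.~Bayer. A short proof of the deformation property of Bridgeland stability conditions. \textit{Math. Ann.} 375 (2019).

\bibitem{bbb} J.-E. Bj\"ork, J.~Borcea, and R.~B{\o}gvad. Subharmonic configurations and algebraic Cauchy transforms of probability measures. arXiv:0912.4650.

\bibitem{bvdk} R.~Bocklandt and J.~van de Kreeke. Deformations of gentle $A_\infty$-algebras. arXiv:2304.10223.

\bibitem{bolognese} B.~Bolognese. A local compactification of the Bridgeland stability manifold. Preprint, 2020.

\bibitem{bridgeland} T.~Bridgeland. Stability conditions on triangulated categories. \textit{Ann. of Math.} 166 (2007).

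\bibitem{bs} T.~Bridgeland and I.~Smith. Quadratic differentials as stability conditions. \textit{Publ. Math. IH\'ES} 121 (2015).

\bibitem{bppw} N.~Broomhead, D.~Pauksztello, D.~Ploog, and J.~Woolf. Partial compactification of stability manifolds via massless semistable objects. Preprint, 2022.

\bibitem{cp} J.~Collins and A.~Polishchuk. Gluing stability conditions. \textit{Adv. Theor. Math. Phys.} 14 (2010).

\bibitem{ddl} O.~De Deken and W.~Lowen. Filtered $cA_\infty$-categories and functor categories. \textit{Appl. Categ. Structures} 26 (2018).

\bibitem{dk} T.~Dyckerhoff and M.~Kapranov. Triangulated surfaces in triangulated categories. \textit{J. Eur. Math. Soc.} 20 (2018).

\bibitem{eh} C.~Evangelatos and F.~Haiden. Gluing abelian categories and stability conditions. arXiv:2608.21201.

\bibitem{fooo} K.~Fukaya, Y.-G. Oh, H.~Ohta, and K.~Ono. \textit{Lagrangian intersection Floer theory: anomaly and obstruction}. AMS/International Press, 2009.

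\bibitem{gmn} D.~Gaiotto, G.~W. Moore, and A.~Neitzke. Spectral networks. \textit{Ann. Henri Poincar\'e} 14 (2013).

\bibitem{gn} R.~C. Gunning and R.~Narasimhan. Immersion of open Riemann surfaces. \textit{Math. Ann.} 174 (1967).

\bibitem{haiden} F.~Haiden. 3-d Calabi--Yau categories for Teichm\"uller theory. arXiv:2104.06018.

\bibitem{hkk} F.~Haiden, L.~Katzarkov, and M.~Kontsevich. Flat surfaces and stability structures. \textit{Publ. Math. IH\'ES} 126 (2017).

\bibitem{hkkp} F.~Haiden, L.~Katzarkov, M.~Kontsevich, and P.~Pandit. Towards categorical K\"ahler geometry. arXiv:2609.00978.

\bibitem{hks} F.~Haiden, L.~Katzarkov, and C.~Simpson. Spectral networks and stability conditions for Fukaya categories with coefficients. arXiv:2112.13623.

\bibitem{ikeda} A.~Ikeda. Mass growth of objects and categorical entropy. arXiv:1612.00995.

\bibitem{joyce} D.~Joyce. Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow. \textit{EMS Surv. Math. Sci.} 2 (2015).

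\bibitem{kawatani} K.~Kawatani. On a deformation of gluing stability conditions. arXiv:2107.13367.

\bibitem{vdk} J.~van de Kreeke. Relative Fukaya categories via gentle algebras. arXiv:2305.09112.

\bibitem{langton} S.~G. Langton. Valuative criteria for families of vector bundles on algebraic varieties. \textit{Ann. of Math.} 101 (1975).

\bibitem{liu} Y.~Liu. Stability conditions on product varieties. \textit{J. Reine Angew. Math.} 770 (2021).

\bibitem{mamaev} D.~Mamaev. Fukaya categories of surfaces with DG coefficients. arXiv:2610.36119.

\bibitem{procesi} C.~Procesi. \textit{Rings with polynomial identities}. Marcel Dekker, 1973.

\bibitem{ty} R.~P. Thomas and S.-T. Yau. Special Lagrangians, stable bundles and mean curvature flow. \textit{Comm. Anal. Geom.} 10 (2002).

\end{thebibliography}

\end{document}
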